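\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\En}{\operatorname{E}}
\newcommand{\FT}{\mathbf{c}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Fourier type depends on the group]
{The Fourier type of a Banach space \\ depends on the group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and results}

Throughout, $X$ is a complex Banach space with norm $|\cdot|_X$, and
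$\Gamma$ is a discrete abelian group, written additively. We regard
the elements of $\Gamma$ as the characters of its compact dual group
$G$, which carries the Haar probability measure. For a finitely
supported $\beta:\Gamma\to\C$, put
$\beta^\vee:=\sum_\gamma\beta(\gamma)\gamma$. We take $1<p\le2$, and
$q=p/(p-1)$ is always the conjugate exponent.

The Hausdorff--Young inequality states that
\begin{equation}\label{eq:HY}
  \|\beta^\vee\|_{L^q(G)}\le\|\beta\|_{\ell^p(\Gamma)}.
\end{equation}
The space $X$ has \emph{Fourier type $p$ with respect to $\Gamma$} if
the vector-valued analogue
\begin{equation}\label{eq:FT}
  \Big\|\sum_{\gamma}\gamma\,x_\gamma\Big\|_{L^q_X(G)}
  \le C\Big(\sum_\gamma|x_\gamma|_X^p\Big)^{1/p}
\end{equation}
holds for all finitely supported families of vectors $x_\gamma\in X$.
The least such $C$ is denoted by $\FT_p(X,\Gamma)$. By \eqref{eq:HY}
and Minkowski's inequality,
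\begin{equation}\label{eq:Lebesgue}
  \FT_p(\ell^p,\Gamma)=\FT_p(L^q,\Gamma)=1
  \qquad\text{for every }\Gamma.
\end{equation}

This notion was introduced by J.~Peetre \cite{Peetre} for the real
line and by M.~Milman \cite{Milman} for general locally compact
abelian groups. Two cases have received most of the attention. The
first is $\Gamma=\Z$ and $G=\T=\R/\Z$, with the characters
$e_k(t)=e^{i2\pi kt}$. Here \eqref{eq:FT} is simply called Fourier
type $p$; it is equivalent to the corresponding inequalities for the
Fourier transforms on $\T$ and on $\R$, see \cite{Konig,GKKT}. For the
second, let $\W_m$ be the direct sum of countably many copies of
$\Z_m=\Z/m\Z$, where $m\ge2$. The dual of $\W_2$ is the Cantor group,
the characters are the Walsh functions, and \eqref{eq:FT} is called
\emph{Walsh type $p$}.

Several results suggest that the choice of an infinite group might be
immaterial. For $p=2$, both conditions characterize the spaces
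isomorphic to a Hilbert space, by the work of S.~Kwapie\'n
\cite{Kwapien}. J.~Bourgain \cite{Bourgain:82,Bourgain:88} proved that
each of them holds for some $p>1$ exactly when $X$ has non-trivial
Rademacher type. M.~E.\ Andersson \cite{Andersson} found a number of
ways of passing from one group to another. For operators in place of
spaces, A.~Hinrichs and M.~Piotrowski \cite{HP} showed that the
classical Fourier type $2$ implies Fourier type $2$ with respect to
every group.

It is an old problem whether Fourier type $p$ and Walsh type $p$ are
the same property and, more generally, whether \eqref{eq:FT} depends
on the infinite group at all. We refer to the survey \cite{GKKT} and
the monograph \cite{PW} for this circle of questions. To our
knowledge, no two infinite groups have been separated for any value of
$p$, either by a space or by an operator.

In this note we solve the problem. For every $p\in(1,2)$, neither of
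the two classical properties implies the other, and we determine all
pairs of discrete groups for which an implication does hold. The
answer involves the following algebraic notion.

Recall that $\Gamma$ has \emph{bounded exponent} if $m\Gamma=\{0\}$
for some integer $m\ge1$. The \emph{$\Gamma$-length} $\len(F)$ of an
abelian group $F$ is the least integer $L\ge1$ for which there is a
chain of subgroups $\{0\}=F_0\subset F_1\subset\dots\subset F_L=F$
such that each factor $F_j/F_{j-1}$ is of one of the following kinds:
\begin{itemize}
  \item a group of order at most $L$,
  \item a group isomorphic to a finite subgroup of $\Gamma$,
  \item a finite or infinite cyclic group; this kind is allowed only
  if $\Gamma$ has unbounded exponent.
\end{itemize}
If there is no such $L$, then $\len(F)=\infty$.

\begin{theorem}\label{general} {\bf (Case of general groups.)}
Let $1<p<2$, and let $\Gamma$ and $\Lambda$ be discrete abelian
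groups. Then {\rm(a)} and {\rm(b)} below are equivalent:
\begin{itemize}
  \item[(a)] every Banach space of Fourier type $p$ with respect to
  $\Gamma$ has Fourier type $p$ with respect to $\Lambda$;
  \item[(b)] the finite subgroups of $\Lambda$ have uniformly bounded
  $\Gamma$-length, and, if $\Gamma$ has bounded exponent, then
  $\Lambda$ is a torsion group.
\end{itemize}
If {\rm(b)} fails, then for every $\eps>0$ there is a Banach space $X$
with $\FT_p(X,\Gamma)\le1+\eps$ and $\FT_p(X,\Lambda)=\infty$.
\end{theorem}

Condition (b) does not involve $p$, and it is easy to test. For
$1<p<2$, it gives the following.
\begin{itemize}
  \item Fourier type $p$ with respect to $\Gamma$ implies the
  classical Fourier type $p$ if and only if $\Gamma$ has unbounded
  exponent.
  \item The classical Fourier type $p$ implies Fourier type $p$ with
  respect to $\Lambda$ if and only if the finite subgroups of
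  $\Lambda$ can be generated by a bounded number of elements. Indeed,
  a group with $d\ge1$ generators has $\Z$-length at most $d$, and a
  group of $\Z$-length $L$ is generated by $L^2$ elements.
  \item Fourier type $p$ with respect to $\W_m$ implies the same with
  respect to $\W_n$ if and only if every prime factor of $n$ divides
  $m$. Indeed, a finite subgroup of $\W_n$ has a chain with at most
  $n$ factors of the form $\Z_r^k$, where $r$ is a prime dividing
  $n$. Such a group embeds in $\W_m$ if $r$ divides $m$, and otherwise
  its $\W_m$-length tends to infinity with $k$.
\end{itemize}

In the classical case, the examples can be chosen with the
unconditionality property of martingale differences (UMD). In
particular, they are superreflexive.

\begin{theorem}\label{classical}
{\bf (Case of the trigonometric and Walsh systems.)}
Let $1<p<2$ and $\eps>0$. There are UMD spaces $X$ and $Y$ such that
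\begin{itemize}
  \item $X$ has Fourier type $p$ with constant at most $1+\eps$, but
  not Walsh type $p$;
  \item $Y$ has Walsh type $p$ with constant at most $1+\eps$, but not
  Fourier type $p$.
\end{itemize}
\end{theorem}

For $p=2$, the problem is one about operators. Given a bounded
$T:X\to Y$, define $\FT_2(T,\Gamma)$ by writing $Tx_\gamma$ in place
of $x_\gamma$ on the left of \eqref{eq:FT}. Here the answer is the
opposite one.

\begin{theorem}\label{two} {\bf (Case of $p=2$.)}
For every bounded operator $T$, the number
$\FT_2(T,\Gamma)\in[0,\infty]$ is the same for all infinite discrete
abelian groups $\Gamma$.
\end{theorem}

All three theorems concern a fixed exponent. We do not decide whether
the supremum of those $p$ for which $\FT_p(X,\Gamma)<\infty$ can
depend on the infinite group $\Gamma$.

A related setting appears in the work of T.~P.\ Hyt\"onen, J.~L.\ Torrea and
D.~V.\ Yakubovich \cite{HTY} on the Littlewood--Paley sums
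$\sum_j\pm S_{I_j}f$, where $S_A$ is the projection onto the
frequencies in $A$, and the $I_j\subset\Z$ are intervals of equal
length; see \cite{CH} for Vilenkin systems. They use the fact that
such intervals can be indexed by an arithmetic progression in order to
trade the random signs for the characters $e_j$. In the converse
direction, they separate overlapping spectra by modulations. We
consider sums of the same form with the signs replaced by characters,
\begin{equation}\label{eq:LPchar}
  \sum_j\la_j(y)\,S_{A_j}f(x),
\end{equation}
where now the $A_j\subset\Gamma$ are arbitrary disjoint sets and the
$\la_j$ belong to a second group $\Lambda$. For consecutive equal
intervals and $\la_j=e_j$, the spectrum of \eqref{eq:LPchar} can be a
two-dimensional progression. The sum is then as large as
\eqref{eq:HY} allows, up to a constant, however many terms it has.
Our main estimate, Corollary~\ref{cor:main}, says that this can only
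happen when the $\la_j$ have an additive structure which is available
in $\Gamma$.

The other tools have the following origins. The study of near
extremizers of \eqref{eq:HY} through additive combinatorics comes from
the work of T.~Eisner and T.~Tao \cite{ET} and M.~Christ
\cite{Christ}. The norm of our examples is a square sum of
$K$-functionals, as in the construction of Davis, Figiel, Johnson and
Pe{\l}czy\'nski \cite{DFJP}.

Most of the work lies in the necessity of (b), which is proved in
Section~\ref{sec:nec}. The sufficiency, in Section~\ref{sec:suff}, is
a combination of known transference arguments.
Theorem~\ref{classical} is obtained in Section~\ref{sec:umd} by
changing one ingredient of the construction, and
Section~\ref{sec:two} deals with $p=2$.

\section{The necessity of the length condition}\label{sec:nec}

In this section $1<p<2$, the groups $\Gamma$ and $\Lambda$ are fixed,
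and $G$ and $H$ are their duals. Constants may depend on $p$ and
$\Gamma$. We write $\pi_\Gamma$ and $\pi_\Lambda$ for the coordinate
projections of $\Gamma\times\Lambda$.

Each of the three kinds of factors in the definition of the length is
stable under taking subgroups and quotients. (For the second kind,
recall that a quotient of a finite abelian group is isomorphic to a
subgroup of it.) Hence, for a subgroup $F'\subset F$,
\begin{equation}\label{eq:len}\begin{gathered}
  \max\{\len(F'),\len(F/F')\}\le\len(F)\le\len(F')+\len(F/F'),\\
  \len(F)\le|F|.
\end{gathered}\end{equation}

For an integer $M\ge1$, call a subset of $\Lambda$ \emph{$M$-small} if
it can be covered by at most $M$ cosets $\la_\nu+F_\nu$, where the
$F_\nu\subset\Lambda$ are subgroups with $\len(F_\nu)\le M$. Subsets
of $M$-small sets are $M$-small, and so are all sets with at most $M$
elements. The union of an $M$-small and an $M'$-small set is
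$(M+M')$-small. The \emph{fibres} of a set
$A\subset\Gamma\times\Lambda$ are the sets
$\{\la:(\gamma,\la)\in A\}$, $\gamma\in\Gamma$.

For a finite subset $A$ of an abelian group, let $\En(A)$ be the
number of quadruples in $A^4$ with $a_1+a_2=a_3+a_4$. We need the
following combination of three known theorems.

\begin{lemma}[Balog--Szemer\'edi--Gowers, Pl\"unnecke, Green--Ruzsa]
\label{lem:Freiman}
For every $\eta>0$ there is an integer $C\ge1$ with the following
property. If $A$ is a finite non-empty subset of an abelian group and
$\En(A)\ge\eta|A|^3$, then there are a set $B\subset A$, a finite
subgroup $K$ and a union $Q$ of cosets of $K$ such that
\begin{itemize}
  \item $|B|\ge|A|/C$, and for every $k\ge1$ the $k$-fold sumset
  $B+\dots+B$ has at most $C^k|B|$ elements;
  \item $B\subset Q$ and $|Q|\le C|B|$;
  \item $Q$ lies in one coset of a group generated by $K$ and at most
  $C$ further elements.
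\end{itemize}
\end{lemma}

Here the Balog--Szemer\'edi--Gowers theorem provides $B$ with
$|B|\ge|A|/C$ and $|B+B|\le C|B|$, and Pl\"unnecke's inequality bounds
the higher sumsets; see \cite{TV}, Chapters 2 and 6. The set $Q$ is
the coset progression given by Theorem~1.1 of \cite{GR}.

The next lemma is of a familiar kind, cf.\ \cite{ET,Christ}.

\begin{lemma}\label{lem:inverse}
For every $\eps\in(0,1)$ there is $\eta>0$, depending only on $\eps$
and $p$, with the following property. If $\beta$ is a finitely
supported function on a discrete abelian group,
$\|\beta\|_{\ell^p}\le1$ and $\|\beta^\vee\|_{L^q}\ge\eps$, then there
is a non-empty set $A\subset\supp\beta$ such that
\[
  \En(A)\ge\eta|A|^3,\qquad |\beta|^p\ge\eta/|A|\quad\text{on }A.
\]
\end{lemma}

\begin{proof}
Let $A_k=\{2^k\le|\beta|<2^{k+1}\}$ and $a_k=2^k|A_k|^{1/p}$, so that
$\sum_k a_k^p\le1$. Real interpolation between $\ell^1\to L^\infty$
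and $\ell^2\to L^2$ shows that $\beta\mapsto\beta^\vee$ maps the
Lorentz space $\ell^{p,q}$ into $L^q$, with a bound depending only on
$p$. Thus, for $\delta\in(0,1)$,
\[
  \Big\|\sum_{k:\,a_k<\delta}(\beta1_{A_k})^\vee\Big\|_{L^q}
  \le C_p\Big(\sum_{k:\,a_k<\delta}a_k^q\Big)^{1/q}
  \le C_p\,\delta^{1-p/q}.
\]
Fix $\delta$ so that this is at most $\eps/2$. There are at most
$\delta^{-p}$ indices with $a_k\ge\delta$, and so one of them
satisfies $\|(\beta1_{A_k})^\vee\|_{L^q}\ge\eps\delta^p/2$. For this
index put $A=A_k$. On $A$ we have
$|\beta|^p\ge2^{kp}\ge\delta^p/|A|$.

Let $g=2^{-k-1}\beta1_A$ and $c=\eps\delta^p/4$. Then $|g|\le1_A$, and
$\|g^\vee\|_{L^q}\ge c|A|^{1/p}$ because $a_k\le1$. The function
$v=|g^\vee|/|A|$ therefore satisfies
\[
  0\le v\le1,\qquad |A|\int v^2\le1,\qquad |A|\int v^q\ge c^q,\qquad
  |A|\int v^4\le\frac{\En(A)}{|A|^3}.
\]
By considering $v\le\tau$ and $v>\tau$ separately, we see that
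$v^q\le\tau^{q-2}v^2+\tau^{-2}v^4$ for every $\tau>0$. Integrating
this with $\tau^{q-2}=c^q/2$ gives
$\En(A)\ge\frac12\tau^2c^q|A|^3$.
\end{proof}

The algebraic structure of $\Gamma$ enters in the following step.

\begin{lemma}\label{lem:projection}
For all $M\ge1$ and $\eta>0$ there is $M'$ with the following
property. If $A\subset\Gamma\times\Lambda$ is a finite non-empty set
with $M$-small fibres and $\En(A)\ge\eta|A|^3$, then there is
$B\subset A$ such that $|B|\ge|A|/M'$ and $\pi_\Lambda(B)$ is
$M'$-small.
\end{lemma}

\begin{proof}
Take $C$, $B$, $K$ and $Q$ from Lemma~\ref{lem:Freiman}. We first
estimate the length of $K$. Let $K_0=K\cap(\{0\}\times\Lambda)$, which
we also regard as a subgroup of $\Lambda$. Since $Q$ is a union of
cosets of $K_0$, one of these cosets contains at least $|K_0|/C$
points of $B$. These points have the same first coordinate. Hence at
least $|K_0|/(CM)$ of them have their second coordinates in a single
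coset of a subgroup $F\subset\Lambda$ with $\len(F)\le M$. Their
differences belong to $K_0\cap F$, which thus has index at most $CM$
in $K_0$. Moreover, $K/K_0$ is isomorphic to the finite subgroup
$\pi_\Gamma(K)$ of $\Gamma$. By \eqref{eq:len},
\begin{equation}\label{eq:lenK}
  \len(\pi_\Lambda(K))\le\len(K)\le L:=M+CM+1.
\end{equation}

Suppose that $\Gamma$ has unbounded exponent. Then adjoining one
generator to a group increases its length by at most $1$. So
$\pi_\Lambda(B)$ lies in one coset of a group of length at most $L+C$,
and we can take $M'=L+C$.

Suppose now that $m\Gamma=\{0\}$, and let $n=|\pi_\Gamma(B)|$. Some
fibre of $B$ has at least $|B|/n$ elements. Hence there are a subgroup
$F_1\subset\Lambda$ with $\len(F_1)\le M$ and a set
\[
  B_0\subset B\cap\big(\{\gamma_0\}\times(\la_0+F_1)\big),\qquad
  |B_0|\ge\frac{|B|}{nM}.
\]
The group $F_2=F_1+\pi_\Lambda(K)$ has length at most $M+L$, by
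\eqref{eq:len} and \eqref{eq:lenK}. Let
$\kappa:\Gamma\times\Lambda\to\Lambda/F_2$ be the natural
homomorphism, and put
\[
  W=\kappa(B),\qquad W'=\{mw:w\in W\}.
\]
It remains to bound $|W|$.

We do so by producing many disjoint translates of $B_0$. Choose
$B_1\subset B$ which $\pi_\Gamma$ maps bijectively onto
$\pi_\Gamma(B)$, and $B_2\subset B$ which $b\mapsto m\kappa(b)$ maps
bijectively onto $W'$. Then the map
\[
  B_0\times B_1\times B_2\ni(b_0,b_1,b_2)\mapsto b_0+b_1+mb_2
\]
is injective. Indeed, the first coordinate of the sum is
$\gamma_0+\pi_\Gamma(b_1)$, and this determines $b_1$. Since $\kappa$
is constant on $B_0$, the image of the sum under $\kappa$ then
determines $m\kappa(b_2)$, and hence $b_2$. Finally $b_0$ is
determined as well. The values of the map lie in the $(m+2)$-fold
sumset of $B$, so that
\[
  \frac{|B|}{nM}\cdot n\cdot|W'|\le C^{m+2}|B|.
\]
Since $\kappa(K)=\{0\}$, the set $W$ lies in a coset of an abelian
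group with at most $C$ generators. In such a group, the equation
$mw=0$ has at most $m^C$ solutions. Therefore
$|W|\le m^C|W'|\le m^CC^{m+2}M$, and $\pi_\Lambda(B)$ is covered by
this many cosets of $F_2$.
\end{proof}

\begin{corollary}\label{cor:main}
For all $M\ge1$ and $\eps>0$ there is $M'$ with the following
property. If $\beta:\Gamma\times\Lambda\to\C$ has finite support with
$M$-small fibres, then there is a set
$\Sigma\subset\Gamma\times\Lambda$ such that $\pi_\Lambda(\Sigma)$ is
$M'$-small and
\[
  \|\beta^\vee-(\beta1_\Sigma)^\vee\|_{L^q(G\times H)}
  \le\eps\|\beta\|_{\ell^p(\Gamma\times\Lambda)}.
\]
\end{corollary}

\begin{proof}
We may assume that $\eps<1$ and $\|\beta\|_{\ell^p}=1$. Let $\eta$ be
given by Lemma~\ref{lem:inverse}, and let $M_1$ be the number which
Lemma~\ref{lem:projection} associates with $M$ and $\eta$. If
$\|\beta^\vee\|_{L^q}\ge\eps$, the two lemmas yield a set $B$ such
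that $\pi_\Lambda(B)$ is $M_1$-small and
$\sum_B|\beta|^p\ge\eta/M_1$. Replace $\beta$ by $\beta-\beta1_B$,
without renormalizing, and repeat. The fibres of the support remain
$M$-small, and the procedure stops after at most $M_1/\eta$ steps. Let
$\Sigma$ be the union of the sets removed.
\end{proof}

We now turn an approximation property of this kind into a Banach
space. Let $\Pol$ be the space of trigonometric polynomials
$\phi=\sum_{\la\in\Lambda}\hat\phi(\la)\la$ on $H$. We call a sequence
of translation invariant norms $\|\cdot\|_{[M]}$, $M\ge1$, on $\Pol$
an \emph{admissible scale} if it has the following three properties.
\begin{itemize}
  \item[(S1)] We have $\|\hat\phi\|_{\ell^p}\le\|\phi\|_{[M]}$ for all
  $\phi\in\Pol$, and $\|\la\|_{[M]}=1$ for all $\la\in\Lambda$.
  \item[(S2)] For all $M$ and $\eps>0$ there is $M'$ such that every
  finite sum $\sum_\gamma\gamma\,\phi_\gamma$, with
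  $\phi_\gamma\in\Pol$, can be written as $g+h$, where $g$ and $h$ are
  $\Pol$-valued trigonometric polynomials on $G$ and
  \[
    \big\|\,\|g\|_{[M']}\big\|_{L^q(G)}\le\sigma,\qquad
    \|h\|_{L^q(G\times H)}\le\eps\sigma,\qquad
    \sigma:=\Big(\sum_\gamma\|\phi_\gamma\|_{[M]}^p\Big)^{1/p}.
  \]
  \item[(S3)] There are finite non-empty sets $E_n\subset\Lambda$ and
  a constant $C_0$ such that $D_n:=\sum_{\la\in E_n}\la\in\Pol$
  satisfies $\|D_n\|_{L^p(H)}\le C_0|E_n|^{1/q}$, and such that, for
  each fixed $M$, the norms of the functionals
  \[
    \Phi_n(\phi):=|E_n|^{-1/q}\sum_{\la\in E_n}\hat\phi(\la)
  \]
  with respect to $\|\cdot\|_{[M]}$ tend to $0$ as $n\to\infty$.
\end{itemize}

\begin{lemma}\label{lem:space}
If there is an admissible scale, then for every $\eps>0$ there is a
Banach space $X$ with $\FT_p(X,\Gamma)\le1+\eps$ and
$\FT_p(X,\Lambda)=\infty$.
\end{lemma}

\begin{proof}
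Fix $\rho>1$. Let $M_0=1$, and let $M_{i+1}$ be the number which (S2)
associates with $M_i$ and $\eps_i:=(\rho-1)\rho^{-i}$. For
$\phi\in\Pol$, define
\begin{equation}\label{eq:norm}\begin{split}
  N_i(\phi)&:=\inf\Big\{\big(\|\psi\|_{[M_i]}^2
    +\rho^{2i}\|\chi\|_{L^q(H)}^2\big)^{1/2}:
    \phi=\psi+\chi,\ \psi,\chi\in\Pol\Big\},\\
  |\phi|_X&:=\Big(\sum_{i=0}^\infty w_iN_i(\phi)^2\Big)^{1/2},
  \qquad w_i:=(1-\rho^{-1})\rho^{-i}.
\end{split}\end{equation}
By (S1) and \eqref{eq:HY},
\[
  2^{-1/2}\|\phi\|_{L^q(H)}\le N_i(\phi)\le\|\hat\phi\|_{\ell^1}.
\]
Since $\sum_iw_i=1$, the same bounds hold for $|\phi|_X$. Thus
$|\cdot|_X$ is a translation invariant norm on $\Pol$, and we let $X$
be the completion.

Consider a finite sum $f=\sum_\gamma\gamma\,\phi_\gamma$ with
$\phi_\gamma\in\Pol$. We claim that
\begin{equation}\label{eq:shift}
  \|N_{i+1}(f)\|_{L^q(G)}
  \le\rho^2\Big(\sum_\gamma N_i(\phi_\gamma)^p\Big)^{1/p}.
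\end{equation}
Take any decompositions $\phi_\gamma=\psi_\gamma+\chi_\gamma$ of the
finitely many coefficients, and put
\[
  \sigma_1=\Big(\sum_\gamma\|\psi_\gamma\|_{[M_i]}^p\Big)^{1/p},\qquad
  \sigma_2=\rho^i\Big(\sum_\gamma
     \|\chi_\gamma\|_{L^q(H)}^p\Big)^{1/p}.
\]
Write $\sum_\gamma\gamma\,\psi_\gamma=g+h$ according to (S2). Then
$f-g=h+\sum_\gamma\gamma\,\chi_\gamma$, and \eqref{eq:Lebesgue} for
the space $L^q(H)$ gives
\[
  \rho^{i+1}\|f-g\|_{L^q(G\times H)}
  \le\rho(\rho-1)\sigma_1+\rho\sigma_2.
\]
At each point of $G$, use the decomposition $f=g+(f-g)$ in the
definition of $N_{i+1}$. As $q\ge2$, we obtain
\[
  \|N_{i+1}(f)\|_{L^q(G)}
  \le\Big(\sigma_1^2+\big(\rho(\rho-1)\sigma_1
      +\rho\sigma_2\big)^2\Big)^{1/2}
  \le\rho^2(\sigma_1^2+\sigma_2^2)^{1/2}.
\]
As $p\le2$, Minkowski's inequality yields
\[
  (\sigma_1^2+\sigma_2^2)^{1/2}
  \le\Big(\sum_\gamma\big(\|\psi_\gamma\|_{[M_i]}^2
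     +\rho^{2i}\|\chi_\gamma\|_{L^q(H)}^2\big)^{p/2}\Big)^{1/p},
\]
and \eqref{eq:shift} follows on taking the infimum.

Let $\sigma=(\sum_\gamma|\phi_\gamma|_X^p)^{1/p}$. For the one term
which \eqref{eq:shift} does not cover, \eqref{eq:Lebesgue} gives
$\|N_0(f)\|_{L^q(G)}\le\|f\|_{L^q(G\times H)}\le\sqrt2\,\sigma$. Using
$p\le2\le q$ once more, together with $w_{i+1}=w_i/\rho$, we find
\[\begin{split}
  \|f\|_{L^q_X(G)}^2
  &\le\sum_{i=0}^\infty w_i\|N_i(f)\|_{L^q(G)}^2\\
  &\le2w_0\sigma^2+\rho^3\sum_{i=0}^\infty w_i
     \Big(\sum_\gamma N_i(\phi_\gamma)^p\Big)^{2/p}
  \le(2w_0+\rho^3)\sigma^2.
\end{split}\]
By density, $\FT_p(X,\Gamma)^2\le2(1-\rho^{-1})+\rho^3$, which is at
most $(1+\eps)^2$ when $\rho$ is close to $1$.

To test the Fourier type with respect to $\Lambda$, take the vectors
$x_\la=\la\in X$ for $\la\in E_n$. They have norm at most $1$. For
$y\in H$, the vector $\sum_{\la\in E_n}\la(y)x_\la$ is a translate of
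$D_n$. Hence
\begin{equation}\label{eq:test}
  \FT_p(X,\Lambda)\ge|E_n|^{-1/p}|D_n|_X.
\end{equation}
Fix $i$. By (S3) and H\"older's inequality,
$|\Phi_n(\chi)|\le C_0\|\chi\|_{L^q(H)}$. For large $n$ we also have
$|\Phi_n(\psi)|\le C_0\rho^{-i}\|\psi\|_{[M_i]}$ for all
$\psi\in\Pol$. For such $n$,
\[
  |E_n|^{1/p}=\Phi_n(D_n)\le\sqrt2\,C_0\rho^{-i}N_i(D_n)
  \le\sqrt2\,C_0\rho^{-i}w_i^{-1/2}|D_n|_X.
\]
Since $\rho^{-i}w_i^{-1/2}\to0$ as $i\to\infty$, it follows from
\eqref{eq:test} that $\FT_p(X,\Lambda)=\infty$.
\end{proof}

To finish, we assume that (b) fails and exhibit an admissible scale.
Put
\[
  \|\phi\|_{[M]}:=\inf\Big\{\sum_\nu\|\hat\phi_\nu\|_{\ell^p}:
  \phi=\sum_\nu\phi_\nu,\
  \text{each }\supp\hat\phi_\nu\text{ is $M$-small}\Big\},
\]
where the sums are finite and $\phi_\nu\in\Pol$. These norms are
translation invariant and satisfy (S1), and
$\|\phi\|_{[M]}=\|\hat\phi\|_{\ell^p}$ whenever $\supp\hat\phi$ is
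$M$-small. The infimum is attained, because it suffices to use one
term for each $M$-small subset of the finite set $\supp\hat\phi$.

Let us check (S2). By the last remark, each $\phi_\gamma$ is a convex
combination of polynomials with $M$-small spectrum whose coefficients
have $\ell^p$ norm equal to $\|\phi_\gamma\|_{[M]}$. Taking products
of the weights, we write the whole family $(\phi_\gamma)_\gamma$ as a
convex combination of families of such polynomials, all with the same
$\sigma$. The conclusion of (S2) is stable under convex combinations.
So we may assume that every $\supp\hat\phi_\gamma$ is $M$-small.

Apply Corollary~\ref{cor:main} to
$\beta(\gamma,\la)=\hat\phi_\gamma(\la)$, for which
$\|\beta\|_{\ell^p}=\sigma$. Put $g=(\beta1_\Sigma)^\vee$ and
$h=\beta^\vee-g$. The bound for $h$ is the assertion of the Corollary.
For each $x\in G$, the polynomial $g(x)\in\Pol$ has $M'$-small
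spectrum. Thus \eqref{eq:Lebesgue} for the space $\ell^p(\Lambda)$
gives
\begin{equation}\label{eq:g}
  \big\|\,\|g\|_{[M']}\big\|_{L^q(G)}
  =\Big\|\sum_\gamma\gamma\,(\beta1_\Sigma)(\gamma,\cdot)
    \Big\|_{L^q_{\ell^p(\Lambda)}(G)}
  \le\|\beta\|_{\ell^p},
\end{equation}
as required.

The failure of (b) is only needed for (S3). By H\"older's inequality,
the norm of $\Phi_n$ with respect to $\|\cdot\|_{[M]}$ is at most
\begin{equation}\label{eq:density}
  \sup\big\{(|E\cap E_n|/|E_n|)^{1/q}:E\text{ is $M$-small}\big\}.
\end{equation}
There are two cases.

In the first case, $\Lambda$ has finite subgroups $E_n$ with
$\len(E_n)\to\infty$. Then $D_n$ equals $|E_n|$ on a set of measure
$1/|E_n|$ and vanishes elsewhere, so that
$\|D_n\|_{L^p(H)}=|E_n|^{1/q}$. If $F\subset\Lambda$ is a subgroup
with $\len(F)\le M$, then by \eqref{eq:len} the index of $E_n\cap F$
in $E_n$ is at least $\len(E_n)-M$. For large $n$, the ratio in
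\eqref{eq:density} is therefore at most $M/(\len(E_n)-M)$, which tends
to $0$.

In the second case, $\Gamma$ has bounded exponent and some
$\la_0\in\Lambda$ has infinite order. Take
$E_n=\{\la_0,2\la_0,\dots,n\la_0\}$. Then $D_n$ has the same
distribution as $e_1+\dots+e_n$ on $\T$, whose $L^p$ norm is at most
$C_pn^{1/q}$. Groups of finite $\Gamma$-length are now finite, and a
coset of a finite group contains at most one point of $E_n$. So the
ratio in \eqref{eq:density} is at most $M/n$.

In both cases the scale is admissible. Lemma~\ref{lem:space} now gives
the last assertion of Theorem~\ref{general}, and with it the
implication (a)$\Rightarrow$(b).

\section{Proof of the Hausdorff--Young estimate. Case of bounded
length}\label{sec:suff}

Fix a Banach space $X$ and abbreviate $\FT(F)=\FT_p(X,F)$. The facts
in the next lemma are essentially known, cf.\
\cite{Andersson,GKKT,Konig,PW}. We include their short proofs.

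\begin{lemma}\label{lem:transfer}
Let $F'$ be a subgroup of a discrete abelian group $F$. Then
\begin{itemize}
  \item[(i)] $\FT(F')\le\FT(F)$;
  \item[(ii)] $\FT(F)\le\FT(F')\,\FT(F/F')$.
\end{itemize}
Moreover, with an absolute constant $C\ge1$,
\begin{itemize}
  \item[(iii)] $\FT(\Z^d)\le\FT(\Z)\le\liminf_{N\to\infty}\FT(\Z_N)$
  for all $d\ge1$;
  \item[(iv)] $\FT(\Z_N)\le C\,\FT(\Z)$ for all $N\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The restriction map $\widehat F\to\widehat{F'}$ preserves the Haar
measure.

(ii) We split the spectrum into cosets of $F'$, which play the role of
equal intervals. Choose a representative $\la_c$ of each $c\in F/F'$.
An $X$-valued trigonometric polynomial on $\widehat F$ can be written
as $f=\sum_c\la_cf_c$, where each $f_c$ has spectrum in $F'$. Let
$U\subset\widehat F$ be the annihilator of $F'$, which is the dual of
$F/F'$. For $u\in U$ we have $f(y+u)=\sum_cc(u)\la_c(y)f_c(y)$. Hence
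\[
  \Big(\int_U|f(y+u)|_X^q\ud u\Big)^{1/q}
  \le\FT(F/F')\Big(\sum_c|f_c(y)|_X^p\Big)^{1/p}.
\]
Take the $L^q$ norm in $y$, use Minkowski's inequality, and estimate
each $f_c$ by means of $\FT(F')$.

(iii) Given a trigonometric polynomial $f$ on $\T^d$, choose
$a\in\Z^d$ such that $k\mapsto k\cdot a$ is injective on its spectrum.
For each $t\in\T^d$, the coefficients of $s\mapsto f(t+sa)$ on $\T$
are those of $f$, up to unimodular factors. Apply \eqref{eq:FT} in
$s$, and integrate the $q$th power in $t$. The second inequality
follows by approximating an integral over $\T$ by its Riemann sums.

(iv) Let $f=\sum_{k=0}^{N-1}e_kx_k$. As in \cite{HTY}, we use the de
la Vall\'ee Poussin kernel $V$, which satisfies $\hat V(k)=1$ for
$|k|\le N$ and $|V(t)|\le C'\min(N,N^{-1}t^{-2})$ for $|t|\le1/2$. It
follows that $f=V*f$, and that both $\|V\|_{L^1(\T)}$ and
$\sup_tN^{-1}\sum_{j=0}^{N-1}|V(j/N-t)|$ are at most an absolute
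constant $C$. By H\"older's inequality,
\[
  \frac1N\sum_{j=0}^{N-1}|f(j/N)|_X^q
  \le\frac{C^{q-1}}N\sum_{j=0}^{N-1}
    \int_\T|V(j/N-t)|\,|f(t)|_X^q\ud t
  \le C^q\|f\|_{L^q_X(\T)}^q.\qedhere
\]
\end{proof}

Now assume that (b) holds, with the lengths bounded by $L$, and that
$\FT(\Gamma)<\infty$. A group of unbounded exponent contains either
$\Z$ or arbitrarily large finite cyclic groups. So (i) and (iii) show
that
\begin{equation}\label{eq:Zd}
  \FT(\Z^d)\le\FT(\Gamma)\quad(d\ge1)\qquad
  \text{if $\Gamma$ has unbounded exponent}.
\end{equation}
By the triangle inequality, $\FT(F)\le|F|$ for every finite $F$.
Together with (i), (iv) and \eqref{eq:Zd}, this shows that each factor
in a chain realizing a length at most $L$ has constant at most
$L+C\FT(\Gamma)$. By (ii), every finite subgroup $F_0$ of $\Lambda$
satisfies
\[
  \FT(F_0)\le\big(L+C\FT(\Gamma)\big)^L.
\]

A finite subset of $\Lambda$ generates a group of the form
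$\Z^d\times F_0$, with $F_0$ finite. By (b), $d=0$ unless $\Gamma$ has
unbounded exponent. Hence (ii) and \eqref{eq:Zd} bound the constants
of all these groups uniformly, and $\FT(\Lambda)<\infty$. This
completes the proof of Theorem~\ref{general}.

\section{Proof of Theorem \ref{classical}}\label{sec:umd}

\begin{lemma}\label{lem:umd}
Let $1<p<2$. Suppose that {\rm(b)} fails and that, for each $M$, the
$M$-small subsets of $\Lambda$ have uniformly bounded finite
cardinality. Then the space $X$ in Theorem~\ref{general} can be chosen
to be UMD.
\end{lemma}

\begin{proof}
Fix $s\in(1,p)$, and consider the translation invariant norms
\[
  \|\phi\|_{[M]}:=\max\big\{\|\hat\phi\|_{\ell^p},\,
    M^{-1}\|\hat\phi\|_{\ell^s}\big\}.
\]
We show that they form an admissible scale. Property (S1) is clear.
For (S3), take the sets $E_n$ from the end of Section~\ref{sec:nec}.
Then $|E_n|\to\infty$, and by H\"older's inequality
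\[
  |\Phi_n(\phi)|\le|E_n|^{1/p-1/s}\|\hat\phi\|_{\ell^s}
  \le M|E_n|^{1/p-1/s}\|\phi\|_{[M]}.
\]

For (S2), choose an integer $k$ with $Mk^{1/p-1/s}\le\eps/2$. Let
$\beta(\gamma,\cdot)$ be obtained from $\hat\phi_\gamma$ by keeping
only $k$ coefficients of largest modulus. The discarded coefficients
are at most $k^{-1/s}\|\hat\phi_\gamma\|_{\ell^s}$ in modulus, and so
\[
  \|\hat\phi_\gamma-\beta(\gamma,\cdot)\|_{\ell^p}
  \le k^{1/p-1/s}\|\hat\phi_\gamma\|_{\ell^s}
  \le\tfrac12\eps\|\phi_\gamma\|_{[M]}.
\]
The support of $\beta$ has $k$-small fibres, and
$\|\beta\|_{\ell^p}\le\sigma$. Let $\Sigma$ be given by
Corollary~\ref{cor:main} with the parameters $k$ and $\eps/2$. Put
$g=(\beta1_\Sigma)^\vee$ and $h=\sum_\gamma\gamma\,\phi_\gamma-g$. The
Corollary and \eqref{eq:HY} on $\Gamma\times\Lambda$ give
$\|h\|_{L^q(G\times H)}\le\eps\sigma$. By assumption,
$\pi_\Lambda(\Sigma)$ has at most $M'$ elements, where $M'$ does not
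depend on the $\phi_\gamma$. A polynomial $\phi$ with at most $M'$
terms satisfies $\|\phi\|_{[M']}=\|\hat\phi\|_{\ell^p}$. Thus
\eqref{eq:g} holds again, and (S2) follows.

Let $X$ be the space \eqref{eq:norm} built from this scale. The
completion of $(\Pol,N_i)$ is isomorphic, with an absolute constant,
to a quotient of a closed subspace of
\[
  Z=\ell^p(\Lambda)\oplus_2\ell^s(\Lambda)\oplus_2L^q(H),
\]
since multiplying the norm of a summand by a constant does not change
its isometry class. Hence $X$ is isomorphic to a subspace of a
quotient of a subspace of $\ell^2(Z)$. The space $\ell^2(Z)$ is UMD,
and this property passes to closed subspaces and quotients; see
\cite{HNVW}, Chapter~4.
\end{proof}

We apply the Lemma twice. If $\Gamma=\Z$ and $\Lambda=\W_2$, then
every cyclic subquotient of $\Lambda$ has order at most $2$. So a
subgroup of length at most $M$ has order at most $(M+1)^M$. This shows
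both that (b) fails and that $M$-small sets have bounded cardinality.
If $\Gamma=\W_2$ and $\Lambda=\Z$, then (b) fails because $\Z$ is not
a torsion group. The only subgroup of finite length is $\{0\}$, and so
$M$-small sets have at most $M$ elements. This proves
Theorem~\ref{classical}.

The constant $1+\eps$ for the space $Y$ cannot be replaced by $1$.
Indeed, if $\FT_p(Y,\Z_2)\le1$, then Lemma~\ref{lem:transfer}(ii)
gives $\FT_p(Y,\Z_{2^k})\le1$ for all $k$, and (iii) gives
$\FT_p(Y,\Z)\le1$.

\section{Independence of the group for $p=2$}\label{sec:two}

Lemma~\ref{lem:inverse} has no counterpart for $p=2$, where every
function is extremal in \eqref{eq:HY}. We can then imitate the
characters of one group by functions with disjoint spectra on another.
This is a variant of the modulation argument in Section~2 of
\cite{HTY}, with general unimodular functions as the modulations.

\begin{lemma}\label{lem:disjoint}
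Let $K$ be a non-trivial compact abelian group, let $E$ be a finite
set of characters of a compact abelian group $H$, and let $\eta>0$.
Then there are $d\ge1$, measurable maps $\Theta:K^d\to H$ and
$w:K^d\to\C$ with finitely many values and $|w|=1$, and trigonometric
polynomials $v_\la$, $\la\in E$, on $K^d$ with pairwise disjoint
spectra, such that
\[
  \|v_\la\|_{L^2(K^d)}\le1,\qquad
  \|w\cdot(\la\circ\Theta)-v_\la\|_{L^2(K^d)}\le\eta.
\]
\end{lemma}

\begin{proof}
The case $|E|\le1$ is trivial. For unimodular functions $u,u'$ on a
compact abelian group, put
$\alpha(u,u')=\sum_\xi|\hat u(\xi)|\,|\widehat{u'}(\xi)|$. This
quantity is at most $1$, and it is multiplicative under tensor
products.

Fix a measurable set $S\subset K$ of measure strictly between $0$ and
$1$. For a pair $\mu\ne\nu$ in $E$, choose $y\in H$ with
$\mu(y)\ne\nu(y)$, and let $\theta:K\to H$ equal $y$ on $S$ and $0$
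elsewhere. Consider the functions
\[
  \overline{\mu\circ\theta}\cdot(\la\circ\theta),\qquad\la\in E.
\]
The one with $\la=\mu$ equals $1$. The one with $\la=\nu$ is
unimodular and non-constant, so its mean has modulus less than $1$.
Thus $\alpha<1$ for these two functions.

For each $\la$, form the tensor product of these functions over all
pairs $(\mu,\nu)$, repeating each pair $n$ times. The result has the
form $u_\la=w\cdot(\la\circ\Theta)$ on some $K^d$, where $\Theta$ is
the sum of the maps $\theta$ in the separate variables, and $w$ does
not depend on $\la$. For large $n$ we have
$\alpha(u_\mu,u_\nu)<\eta^2/|E|$ whenever $\mu\ne\nu$.

Partition the dual of $K^d$ into sets $A_\la$, $\la\in E$, so that
$|\hat u_\la|=\max_\mu|\hat u_\mu|$ on $A_\la$. Then
\[
  \|u_\la-S_{A_\la}u_\la\|_{L^2(K^d)}^2
  =\sum_{\mu\ne\la}\sum_{\xi\in A_\mu}|\hat u_\la(\xi)|^2
  \le\sum_{\mu\ne\la}\alpha(u_\la,u_\mu)<\eta^2.
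\]
It remains to take $v_\la=S_{A'_\la}u_\la$ for a sufficiently large
finite set $A'_\la\subset A_\la$.
\end{proof}

We can now prove Theorem~\ref{two}. By symmetry, it suffices to show
that $\FT_2(T,\Lambda)\le\FT_2(T,\Gamma)$ when $\Gamma$ is infinite.
If $\Gamma$ has unbounded exponent, put $\Delta=\Z$. Otherwise, by
Pr\"ufer's theorem, $\Gamma$ is an infinite direct sum of cyclic
groups of bounded order. It then contains $\W_r$ for some prime $r$,
and we put $\Delta=\Z_r$. The proofs of (i) and (iii) in
Lemma~\ref{lem:transfer} apply to operators without change, so that in
both cases
\[
  \FT_2(T,\Delta^d)\le\FT_2(T,\Gamma)\qquad\text{for all }d\ge1.
\]

Let $E\subset\Lambda$ be finite, and let $x_\la\in X$ for $\la\in E$.
Apply Lemma~\ref{lem:disjoint}, with $K$ and $H$ the duals of $\Delta$
and $\Lambda$. Fix $y\in H$. Since the spectra of the $v_\la$ are
disjoint, the squared norms of the Fourier coefficients of
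$\sum_\la\la(y)v_\la x_\la$ add up to at most $\sum_\la|x_\la|_X^2$.
As $|w|=1$, it follows that
\[
  \Big\|\sum_{\la\in E}\la\big(y+\Theta(\cdot)\big)\,Tx_\la
  \Big\|_{L^2_Y(K^d)}
  \le\FT_2(T,\Gamma)\Big(\sum_{\la\in E}|x_\la|_X^2\Big)^{1/2}
    +\eta\sum_{\la\in E}|Tx_\la|_Y.
\]
By Fubini's theorem and translation invariance, the $L^2(H)$ norm in
$y$ of the left-hand side equals
$\|\sum_\la\la\,Tx_\la\|_{L^2_Y(H)}$. Letting $\eta\to0$, we obtain
$\FT_2(T,\Lambda)\le\FT_2(T,\Gamma)$.

In particular, an operator has Walsh type $2$ if and only if it has
Fourier type $2$, with the same constant. By Theorem~\ref{classical},
$p=2$ is the only exponent in $(1,2]$ for which either of the two
implications holds.

\end{document}
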